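# Spheres that cannot be partitioned and smooth fans that cannot be shelled

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ we construct simplicial $d$-spheres and $d$-balls that are constructible but not partitionable. This answers a question of Duval, Goeckner, Klivans and Martin, and shows that Stanley's partitionability conjecture fails even for spheres. We deduce that the depth of a Gorenstein Stanley–Reisner ring can exceed its Stanley depth by an arbitrary amount, which disproves a conjecture of Katthän. We also construct a smooth complete fan that is not shellable.

## 1. Introduction

A pure simplicial complex is *partitionable* if its set of faces is a disjoint union of intervals $[R(F),F]$, one for each facet $F$. It is *shellable* if its facets can be ordered so that each facet after the first meets the union of the earlier ones in a union of codimension-one faces. A pure $d$-complex is *constructible* if it is a simplex, or the union of two constructible $d$-complexes whose intersection is a constructible $(d-1)$-complex.

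Shellable complexes are both partitionable and constructible. Boundaries of polytopes are shellable [BrM]. A basic problem is how much of this survives without convexity.

### Previous results

**Spheres.** Lickorish [Li] found non-shellable 3-spheres. Hachimori and Ziegler [HZ] showed that a knotted triangle prevents constructibility, and Lutz [Lu] used this to build a non-constructible 3-sphere with 13 vertices. Benedetti and Menara [BeM] recently used links to find a constructible 3-sphere that is not shellable.

None of these results excludes a partition. Stanley [St] conjectured that every Cohen–Macaulay complex is partitionable, and hence every sphere and ball. Duval, Goeckner, Klivans and Martin [DGKM] disproved the general conjecture, and Juhnke-Kubitzke and Venturello [JV] gave a balanced counterexample. These complexes are not manifolds. Question 4.1 of [DGKM] asks whether every simplicial ball is partitionable.

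**Stanley depth.** The example of [DGKM] has depth 4 and Stanley depth 3. Katthän [Ka] conjectured that $\operatorname{sdepth}\ge\operatorname{depth}-1$ for every quotient of a polynomial ring by a monomial ideal.

**Fans.** A complete simplicial fan in $\mathbb R^d$ determines a star-shaped simplicial $(d-1)$-sphere. Kleinschmidt and Smilansky [KS] proved that this sphere is partitionable; see also [KO]. It is shellable if the fan is projective. A shelling is the ordering of cones used in [Fu, §5.2] to decompose a smooth toric variety into affine cells. To my knowledge, no non-shellable complete fan has been published, smooth or not.

### New results

**Theorem A.** *For every $d\ge3$ there are a simplicial $d$-sphere and a simplicial $d$-ball that are constructible but not partitionable. Every closed connected PL manifold of dimension at least 3 has a non-partitionable triangulation.*

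The dimension is optimal for spheres and balls, since all 2-spheres and 2-balls are shellable.

**Theorem B.** *There are $c>0$ and simplicial $(4r-1)$-spheres $S_r$, for $r\ge1$, such that over every field*
$$\operatorname{depth}\Bbbk[S_r]-\operatorname{sdepth}\Bbbk[S_r]\ge cr .$$

So Katthän's conjecture fails, even for Gorenstein rings. His conjecture on Betti posets [Ka], which implies it, fails too.

**Theorem C.** *For every $d\ge22$ there is a smooth complete fan in $\mathbb R^d$ whose simplicial sphere is not shellable.*

Theorems A and C rest on one principle. A partition or a shelling behaves rigidly away from a small exceptional set, whose size is controlled by the number of low-dimensional faces. We plant more local obstructions than there are exceptions.

The use of the pigeonhole principle and of Ziegler's ball is inspired by [DGKM]. The rigid local structure in Section 2 is that of Lackenby's taut ideal triangulations [La]. The obstruction in Section 4 is a directed cycle of the kind found by Edmonds, Fukuda and Mandel in non-Euclidean oriented matroids [BLSWZ, Ch. 10]. Modifying many points of a periodic arrangement at once is an idea used by Liu [Liu] for another purpose.

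## 2. A non-partitionable sphere

### 2.1. The local obstruction

Ziegler's 3-ball $Z$ [Zi] has vertices $0,\dots,9$ and the following 21 facets.

> 0123, 0125, 0237, 0256, 0267, 1234, 1249, 1256, 1269, 1347, 1457,
> 1458, 1489, 1569, 1589, 2348, 2367, 2368, 3478, 3678, 4578.

It is constructible, being the union of two shellable balls that meet in a disc [DGKM, §3.1]. Its boundary is the union of the two discs

> $D$: 013, 015, 056, 569, 269, 249, 268, 678,
>
> $D'$: 067, 037, 137, 157, 578, 589, 489, 248.

Their common boundary is the cycle $C=(0,3,1,5,9,4,2,8,7,6)$, which passes through all ten vertices. We need two facts.

1. The 16 boundary triangles lie in 16 different facets. This is read off from the lists.
2. There are 14 interior edges. Indeed, $Z$ has $(4\cdot21+16)/2=50$ triangles, hence $10+50-21-1=38$ edges, and 24 of them lie on the boundary.

**Lemma 1.** *Let $M$ be a partitionable triangulated closed 3-manifold with $n$ vertices. Then any family of subcomplexes of $M$ isomorphic to $Z$, no two sharing a facet, has at most $2n-6$ members.*

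*Proof.* Fix a partition, and say that $F$ *owns* the faces in $[R(F),F]$. The number of facets with $|R(F)|=i$ is the entry $h_i$ of the $h$-vector. The relations $f_2=2f_3$ and $\chi(M)=0$ give $h_0=h_4=1$ and $h_1=h_3=n-4$. So exactly $2n-6$ facets have $|R(F)|\ne2$. It suffices to show that every copy of $Z$ contains one of them.

Let $e$ be an edge of $M$. The facets and triangles containing $e$ alternate in a cycle, and each of these triangles is owned by one of its two facets. A facet owns both of its triangles at $e$ if and only if it owns $e$. Hence exactly one facet owns both. The cycle has equally many facets and triangles, so exactly one facet owns neither.

Suppose that every facet $F$ of some copy of $Z$ has $|R(F)|=2$. In each such $F$, *mark* the two opposite edges $R(F)$ and $F\setminus R(F)$. The first is the only edge at which $F$ owns both triangles. The second is the only edge at which it owns neither. There are 42 marks in all.

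All facets of $M$ at an interior edge of $Z$ belong to $Z$. So each interior edge receives exactly two marks. This leaves $42-28=14$ marks on boundary edges.

On the other hand, every triangle of a tetrahedron contains one edge from each opposite pair. So each of the 16 facets with a boundary triangle marks a boundary edge. This gives $16\le14$, a contradiction. ∎

### 2.2. Packing many copies

**Lemma 2.** *Let $q,T\ge1$ and $m=9T+1$. There is a constructible 3-ball with $(9q+1+2T)m+3$ vertices that contains $qTm$ copies of $Z$, no two sharing a facet.*

*Proof.* We use two standard facts. Cones over 2-discs and 2-spheres are constructible 3-balls. If two constructible 3-balls intersect exactly in a disc lying in both boundaries, their union is a constructible 3-ball.

**Triangulated cylinders.** Put $k=9q$. Call the integer points $(i,x)$ of the flat cylinder $[0,k]\times(\mathbb R/m\mathbb Z)$ *grid points*. Triangulate the cylinder using all edges between grid points with vectors $(0,1)$, $(1,0)$ and $(1,1)$.

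Each triangle has exactly one edge with vector $(0,1)$. Flip all interior edges of this kind, so that they become edges with vector $(2,1)$. Let $K_t$ be the image of the result under the shear $(i,x)\mapsto(i,x+ti)$. The interior edges of $K_t$ are all edges with vectors
$$(1,t),\qquad(1,t+1),\qquad(2,2t+1).$$
All $K_t$ have the same two boundary cycles. Cone these off with two fixed new vertices to obtain 2-spheres $\widehat K_t$.

**The induction.** We build constructible balls $W_0\subset\dots\subset W_T$ with $\partial W_t=\widehat K_t$. Let $W_0$ be the cone over $\widehat K_0$. The edges between grid points that are added in step $t$ will have vectors
$$(1,t+1),\qquad(2,2t+1),\qquad(g,gt)\quad(2\le g\le9).\tag{1}$$
All second coordinates that occur lie in $[0,9T]$, and $m>9T$. So the vectors (1) are distinct modulo $m$, and no edge of $W_{t-1}$ has one of them.

The edges with vector $(1,t)$ belong to both $K_{t-1}$ and $K_t$. They form $m$ disjoint paths
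$$(0,x),\ (1,x+t),\ \dots,\ (k,x+kt)\qquad(x\in\mathbb Z/m\mathbb Z),$$
which cut the cylinder into $m$ strips without interior vertices. We treat the strips one at a time.

Let $P$ be the strip between paths $x$ and $x+1$, and let $v_0,\dots,v_k$ be path $x$. Let $P^-$ and $P^+$ be the triangulations of $P$ in $K_{t-1}$ and $K_t$. Take two new vertices $h,h'$.

(a) Glue the cone $h*P^-$ to the current ball along $P^-$. On the boundary, this replaces $P^-$ by $h*\partial P$.

(b) For $j=0,\dots,q-1$, take a copy of $Z$ whose cycle $C$ is $(v_{9j},v_{9j+1},\dots,v_{9j+9})$. Then $Z\cup(h*D)$ is a constructible ball with boundary $D'\cup(h*C)$.

The nonconsecutive pairs among $v_{9j},\dots,v_{9j+9}$ have vectors $(g,gt)$ with $2\le g\le9$. They are used for no other $j$ and no other strip, so they are not yet edges. Hence $Z\cup(h*D)$ meets the current ball exactly in the cone from $h$ over the path $v_{9j},\dots,v_{9j+9}$. This is a disc in both boundaries. Glue along it.

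(c) Steps (a) and (b) have replaced $P^-$ on the boundary by a disc $E$ with $\partial E=\partial P$. The diagonals of $P^+$ have vectors $(1,t+1)$ and $(2,2t+1)$ and belong to no other strip, so they are not yet edges. Every triangle of $P^+$ contains a diagonal. Thus $P^+$ meets the current ball exactly in $\partial P$.

It follows that $E\cup P^+$ is a simplicial 2-sphere, and that $h'*(E\cup P^+)$ meets the current ball exactly in $E$. Glue along $E$.

After all strips have been treated, the boundary is $\widehat K_t$. Each step adds $2m$ vertices and $qm$ copies of $Z$. Since $W_0$ has $(k+1)m+3$ vertices, $W_T$ is the required ball. ∎

### 2.3. Proof of Theorem A

Take $q=11$ and $T=29$, so that $m=262$. Let $W$ be the ball of Lemma 2, and let $S=W\cup(v*\partial W)$ for a new vertex $v$.

Then $S$ is a constructible 3-sphere with $n=41\,400$ vertices. It contains $83\,578$ copies of $Z$, whereas $2n-6=82\,794$. By Lemma 1, $S$ is not partitionable.

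The ball $W$ is not partitionable either. Otherwise, take a partition of the 2-sphere $\partial W$ and add $v$ to both ends of each interval. This would extend a partition of $W$ to one of $S$.

Links in a partitionable complex are partitionable: the intervals $[R(F)\setminus\sigma,\,F\setminus\sigma]$ with $F\supseteq\sigma$ partition the link of $\sigma$. So iterated suspensions of $S$ and iterated cones over $W$ are not partitionable. They are constructible, which proves the first assertion.

Now let $M$ be a closed connected PL $d$-manifold with a fixed triangulation.

If $d=3$, repeat the construction with $q=T$ large. The resulting sphere has $O(q^2)$ vertices and at least $9q^3$ copies of $Z$. Form its connected sum with $M$ along a facet containing $v$, and apply Lemma 1.

If $d>3$, take the $(d-3)$-fold suspension of $S$, and let $\sigma$ consist of one apex from each suspension. Form the connected sum with $M$ along a facet disjoint from $\sigma$. The link of $\sigma$ is still $S$. ∎

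## 3. Proof of Theorem B

By [HVZ], $\operatorname{sdepth}\Bbbk[\Delta]$ is the largest $s$ such that the faces of $\Delta$ can be partitioned into intervals $[R,G]$ with every $|G|\ge s$.

Let $S$ be the sphere above, let $N$ be its number of faces, and let $S_r$ be the join of $r$ copies of $S$. This is a $(4r-1)$-sphere, so $\Bbbk[S_r]$ is Gorenstein of depth $4r$. Its faces are the tuples $(\sigma_1,\dots,\sigma_r)$ of faces of $S$, and its intervals are products $\prod_i[R_i,G_i]$.

Fix any partition of $S_r$ into intervals. Choose a face uniformly at random, and let $\prod_i[R_i,G_i]$ be the interval containing it.

Fix all coordinates except the $i$th. The partition of $S_r$ then induces a partition of $S$ into intervals $[R_i,G_i]$. Since $S$ is not partitionable, one of these has $|G_i|\le3$. Therefore $\Pr(|G_i|\le3)\ge1/N$ for each $i$.

The expected value of $\sum_i|G_i|$ is thus at most $4r-r/N$. Hence $\operatorname{sdepth}\Bbbk[S_r]\le4r-r/N$. ∎

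## 4. A non-shellable smooth complete fan

We use the following standard results. A triangulation of a vector configuration is a simplicial fan, generated by some of the vectors, that covers the cone they span.

* **(F1)** Heights on a vector configuration induce a regular subdivision. Its restriction to a face is the regular subdivision induced by the restricted heights. If the configuration has only one linear dependence up to scale, the subdivision is determined by the signs of that dependence and the sign of its value on the heights [DRS, Ch. 2].
* **(F2)** Two labelled vector configurations with the same oriented matroid have the same triangulations [DRS, §4.1].
* **(F3)** Every rational fan is a subfan of a complete rational fan [EI]. Every rational fan has a smooth refinement that contains all its smooth cones [CLS, Theorem 11.1.9].
* **(F4)** (Gallai–Witt.) Fix a finite set $X\subset\mathbb Z^3$ and a number of colours. Every colouring of the lattice points of a sufficiently large ball has a monochromatic set $z_0+rX$, with $z_0\in\mathbb Z^3$ and $r$ a positive integer [GRS, §2.3].

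The plan is to encode a periodic arrangement of planes in $\mathbb R^3$ as a fan, using the Cayley trick. A shelling of the fan must sweep most of the arrangement consistently with a linear function. We alter the arrangement locally so that every such sweep runs into a cycle.

### 4.1. Nineteen linear forms

With indices modulo 3, define on $\mathbb R^3$
$$A_i=x_i,\qquad B_i=2x_{i+1}+x_{i+2},\qquad H=x_1+x_2+x_3.$$
We also use the auxiliary forms $B_i'=\tfrac12x_{i+1}+x_{i+2}$.

For $\alpha>0$, each $3\times3$ determinant of the six forms $x_i$ and $\alpha x_{i+1}+x_{i+2}$ is, up to sign, one of the polynomials $0,1,\alpha,\alpha^2,1+\alpha^3$. Therefore $(A_i,B_i)_i$ and $(A_i,B'_i)_i$ have the same oriented matroid. The only dependent triples are $\{B_i,A_{i+1},A_{i+2}\}$.

In the cyclic sequence
$$A_1,\ B_1,\ A_2,\ B_2,\ A_3,\ B_3\tag{2}$$
any three consecutive forms are *unimodular*, that is, a basis of $(\mathbb Z^3)^*$. The pair $B_i,A_{i+1}$ vanishes on $e_i$. The pair $A_{i+1},B_{i+1}$ vanishes on $2e_i-e_{i+2}$. Let $\mathcal D$ be the set of these six vectors. Note that $H=1$ on $\mathcal D$.

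Put $q_0=0$, $q_1=(0,1,-1)$ and $q_2=(1,0,-1)$. Define $\gamma_g\in SL_3(\mathbb Z)$ by
$$\gamma_g(x)=x+7H(x)q_g .$$
For $g=0,1,2$, *group $g$* consists of the six forms $A_i^g=A_i\circ\gamma_g^{-1}$ and $B_i^g=B_i\circ\gamma_g^{-1}$. Its six directions are $\gamma_g\mathcal D=\mathcal D+7q_g$. *Group 3* consists of $H$ alone.

List all these forms, with repetitions, as $\ell_1,\dots,\ell_{19}$.

**Lemma 3.** *Every nonzero linear form $f$ is strictly positive or strictly negative on one of the sets $\gamma_0\mathcal D,\gamma_1\mathcal D,\gamma_2\mathcal D$.*

*Proof.* Put $\mu=\max(|f(q_1)|,|f(q_2)|)$. The difference of two vectors of $\mathcal D$ is $aq_1+bq_2$ with $|a|,|b|\le3$. So if $f$ does not have a constant strict sign on $\mathcal D$, then $|f|\le6\mu$ on $\mathcal D$. In that case $\mu>0$, because $\mathcal D$ spans $\mathbb R^3$. Choose $g$ with $|f(q_g)|=\mu$. Then $f$ has the sign of $f(q_g)$ on all of $\mathcal D+7q_g$. ∎

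Form a graph on the 2-element subsets of $\{1,\dots,19\}$. Two pairs are adjacent if their union is a triple whose forms are unimodular. Let $\mathcal G$ be the component containing $\{H,A_3^0\}$.

**Lemma 4.** *For $g=0,1,2$, the six consecutive pairs (2) of group $g$ belong to $\mathcal G$.*

*Proof.* These six pairs form a cycle in the graph. The triple $H,A_i,B_i$ is unimodular and $H\circ\gamma_g=H$. So $\{A_i^g,B_i^g\}$ is adjacent to $\{H,A_i^g\}$.

As forms, $A_1^1=x_1$ and $A_2^2=x_2$. So $\{H,A_1^1\}$ and $\{H,A_2^2\}$ are adjacent to $\{H,A_3^0\}$. ∎

### 4.2. A triangulated cone

Choose generic points $c_0,\dots,c_3\in\mathbb R^3$. For $i$ in group $g$, put
$$\lambda_i(x)=\ell_i(x-c_g)+\tfrac12 .$$
Let $m$ be a large integer. *Family $i$* consists of the $2m$ planes $\lambda_i=s+\frac12$, for integers $-m\le s<m$.

A *vertex* is a point on three of these planes with independent forms. For $g=0,1,2$, a *joint* of group $g$ is a point of $c_g+\mathbb Z^3$ at which all $|\lambda_i|<m$. By genericity, exactly six planes pass through a joint, one from each family of its group.

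Let $b_1,\dots,b_{19}$ be the standard basis of $\mathbb Z^{19}$. In the lattice $\mathbb Z^{19}\times(\mathbb Z^3)^*\cong\mathbb Z^{22}$, consider the vectors
$$u_{i,s}=(b_i,\ s\ell_i)\qquad(1\le i\le19,\ -m\le s\le m).$$
Give $u_{i,s}$ the height $s^2/2-s\lambda_i(0)$.

A linear functional on $\mathbb R^{22}$ takes the value $s\ell_i(x)-\mu_i$ on $u_{i,s}$, for some $x\in\mathbb R^3$ and $\mu\in\mathbb R^{19}$. For fixed $i$, this value minus the height is largest when $s$ is nearest to $\lambda_i(x)$. So the maximal cells of the regular subdivision are
$$\sigma(x)=\{u_{i,s}:\ s\text{ is an integer of }[-m,m]\text{ nearest to }\lambda_i(x)\},$$
one for each vertex $x$.

Let $J(x)$ be the set of families with a plane through $x$. The cell $\sigma(x)$ contains two vectors, a *lower* and an *upper* one, for each $i\in J(x)$. It contains one vector for every other $i$. Its linear dependences are
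$$\sum_{i\in J(x)}a_i\,(\text{upper}_i-\text{lower}_i)=0,\qquad\text{where }\sum_{i\in J(x)}a_i\ell_i=0.\tag{3}$$

Choose a generic $\delta\in\mathbb R^{19}$, with $\delta_i$ very close to $0$ for the $A$-families and very close to $2$ for the $B$-families. Refine every cell using the heights $s\delta_i$ on $u_{i,s}$. By (F1), these refinements fit together.

The same calculation as before describes the refinement of $\sigma(x)$. Its maximal cones correspond to the vertices $y$ of the simple arrangement $\{\ell_i=\delta_i\}_{i\in J(x)}$. The cone of $y$ contains the lower vector of family $i$ if $\ell_i(y)\le\delta_i$, and the upper vector if $\ell_i(y)\ge\delta_i$. In particular, the refinement is a triangulation.

**The modification.** At every joint $x$ of every group $g\le2$, triangulate $\sigma(x)$ differently. Use the rule just given, but with $B_i'\circ\gamma_g^{-1}$ in place of $B_i^g$. By (3), this substitution preserves the oriented matroid of the cell. By (F2), the result is a triangulation of the actual cell $\sigma(x)$.

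We check that the triangulations still fit together. Consider a common face of $\sigma(x)$ and another maximal cell $\sigma(x')$. A family with two vectors in this face has a plane through both $x$ and $x'$. So the forms of these families have rank at most 2.

If these forms are independent, the face is simplicial. Otherwise they are a triple $B_i^g,A_{i+1}^g,A_{i+2}^g$, and the face has a single dependence. Its value on the heights is
$$\delta_{B_i^g}-\alpha\,\delta_{A_{i+1}^g}-\delta_{A_{i+2}^g},$$
with $\alpha=2$ before the modification and $\alpha=\frac12$ after it. Both values are positive. By (F1), the triangulation of the face is unchanged.

Call the resulting triangulation $\mathcal T$, and call its maximal cones *tiles*. A tile in $\sigma(x)$ is *located at* $x$.

A tile has two consecutive vectors from each of three families and one vector from every other family. So it determines three planes with independent forms. Conversely, three such planes determine exactly one tile, located at their common point.

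Call a tile *good* if its three forms are unimodular. A good tile is a smooth cone: differences of its generators give a basis of $0\times(\mathbb Z^3)^*$, and the generators project onto all the $b_i$.

### 4.3. Lines and hexagons

For a tile $p$, let $p_i\in\frac12\mathbb Z$ be the average of the values $s$ with $u_{i,s}\in p$.

A *line* $L$ is a pair of nonparallel planes of the arrangement. We also write $L$ for their intersection. The two planes determine four vectors $u_{i,s}$, which span a cone $\sigma_L$. The *tiles of $L$* are those containing $\sigma_L$. A *ridge* is a cone of dimension 21.

**Lemma 5.** *Let $d$ be a direction vector of $L$. The tiles of $L$ can be linearly ordered so that the following hold.*

1. *Each tile has two ridges obtained by omitting a vector of its third doubled family. They are shared with the previous and the next tile, when these exist.*
2. *The number $p_i$ weakly increases along the order if $\ell_i(d)>0$, and weakly decreases if $\ell_i(d)<0$.*
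3. *The locations of the tiles move weakly in direction $d$.*

*Proof.* Let $P$ be the pair of families of $L$. The map
$$(a,\ell)\mapsto\big((a_i)_{i\notin P},\ \ell(d)\big)$$
has kernel the span of $\sigma_L$. So it sends the tiles of $L$ to a triangulation of the cone spanned by the vectors $(b_i,s\ell_i(d))$ with $i\notin P$.

Intersect this cone with the line on which all $a_i=1$. We get a segment, subdivided into one interval for each tile. Order the tiles along this segment by increasing last coordinate.

An endpoint of such an interval is a sum of one generator from each family outside $P$. It therefore lies in the relative interior of the image of one of the two ridges in (1). This proves (1). The later endpoint uses the vector of the doubled family with larger $s\ell_i(d)$, which proves (2).

For (3), let $p$ be located at $x$, with third family $i$, so that $p_i=\lambda_i(x)$. Let $p'$ be a tile of $L$ located at $x+td$ with $t>0$. Then $p'_i-p_i$ has the strict sign of $\ell_i(d)$. By (2), $p'$ comes after $p$. ∎

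At a joint of group $g$, the six consecutive triples of (2) give six good tiles. Consecutive ones lie on a common line. We call this cycle of tiles the *hexagon* of the joint.

**Lemma 6.** *Going once around the hexagon, every step moves forward along its line, where the six lines are directed by the vectors of $\gamma_g\mathcal D$.*

*Proof.* By linear equivalence and cyclic symmetry, it suffices to take $g=0$ and check the two steps
$$p=\{A_1,B_1,A_2\}\ \longrightarrow\ p'=\{B_1,A_2,B_2\}\ \longrightarrow\ p''=\{A_2,B_2,A_3\}.$$
The tiles at the joint are read from the arrangement $A_i=0$, $B_i'=2$, up to an arbitrarily small perturbation.

In that arrangement $p$ is the point $(0,0,2)$, where $B_2'=1<2$. So $p$ has only the lower vector of family $B_2$, while $p'$ has both. Since $B_2(e_1)>0$, Lemma 5(2) shows that $p'$ follows $p$ in direction $e_1$.

Next, $p'$ is the point $(1,0,2)$, where $A_3>0$. So $p'$ has only the upper vector of family $A_3$, while $p''$ has both. Since $A_3(2e_1-e_3)<0$, the tile $p''$ follows $p'$ in direction $2e_1-e_3$. ∎

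All six directions satisfy $H=1$. The hexagon is thus a closed path that rises at every step.

### 4.4. The fan

Apply to $\mathcal T$ all $2^{19}$ sign changes of the first 19 coordinates. The resulting cones form a fan. Indeed, two reflected copies meet only where the coordinates on which their signs differ are zero. That condition cuts out a face of every cone, and the two reflections agree there.

By (F3), extend this fan to a complete rational fan $\Sigma_0$. Let $\Sigma$ be a smooth refinement that contains all smooth cones of $\Sigma_0$.

Every reflected copy of a good tile is then a maximal cone of $\Sigma$. Each maximal cone of $\Sigma$ lies in a unique maximal cone of $\Sigma_0$, its *carrier*.

Suppose that $\Sigma$ has a shelling. For a good tile $p$, let $\tau(p)$ be the earliest position in the shelling of a reflected copy of $p$. Distinct good tiles have distinct values of $\tau$.

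Consider the sequence of values of $\tau$ on the good tiles of a line. A *turn* is a local minimum or local maximum of this sequence other than its first or last term.

**Lemma 7.** *Each line has at most nine turns.*

*Proof.* Let $p^-,p,p^+$ be consecutive good tiles of $L$ with $\tau(p)<\tau(p^\pm)$. Let $F$ be the copy of $p$ at position $\tau(p)$, and let $\sigma\subset F$ be the corresponding copy of $\sigma_L$. There are only four possibilities for $\sigma$, since $\sigma_L$ involves two families.

In a shelling, each maximal cone containing $\sigma$, except the first, shares a ridge containing $\sigma$ with an earlier maximal cone. So there is a walk from $F$ to the first maximal cone $F_\sigma$ containing $\sigma$ that crosses only such ridges and always moves to an earlier cone. Successive carriers along this walk are equal or share a ridge containing $\sigma$.

Suppose a carrier is a copy of a tile $q$ of $L$ lying strictly between $p^-$ and $p^+$. Its ridges containing $\sigma$ are of two kinds.

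* A ridge omitting the only vector of some family lies in a coordinate hyperplane. It is shared with another reflected copy of $q$.
* A ridge omitting a vector of the third doubled family is shared with a copy of a neighbour of $q$ on $L$, by Lemma 5(1).

The walk cannot enter a copy of $p^-$ or $p^+$, because these are maximal cones of $\Sigma$ that come after $F$. So the carrier of $F_\sigma$ is a copy of a tile strictly between $p^-$ and $p^+$.

For different local minima these open ranges of tiles are disjoint. Different local minima therefore give different $\sigma$. There are thus at most four local minima, and hence at most five local maxima. ∎

### 4.5. Proof of Theorem C

We show that the shelling cannot exist when $m$ is large.

**Step 1: a large region without turns.** There are $O(m^2)$ lines, hence $O(m^2)$ turns. For fixed $\rho$, the region where all $|\lambda_i|<m$ contains $\Omega(m^3)$ disjoint balls of radius $\rho$. So for large $m$, one such ball $U$ contains the location of no turn. By Lemma 5(3), $\tau$ is strictly monotone on the good tiles of any line that are located in $U$.

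For $P=\{i,j\}\in\mathcal G$, let $L_P$ be the line $\lambda_i=\lambda_j=\frac12$. If $P$ and $P'$ are adjacent, then $L_P$ and $L_{P'}$ meet in a point $c_{PP'}$. Whenever $z\in\mathbb Z^3$ and $c_{PP'}+z\in U$, the lines $L_P+z$ and $L_{P'}+z$ have a common good tile located at that point. These points recur periodically along each line.

Shrink $U$ by a sufficiently large constant, independent of $\rho$ and $m$, to a concentric ball $U'$. For each lattice point $z\in U'$, all points $c_{PP'}+z$ and $c_g+z$ then lie in $U$. Also, each line $L_P+z$ has at least two good tiles located in $U$.

Let $d_P(z)$ be the primitive integer direction of $L_P+z$ in which $\tau$ increases on these tiles. Colour $z$ by the *pattern* $(d_P(z))_{P\in\mathcal G}$. There are at most $2^{|\mathcal G|}$ patterns.

**Step 2: some pattern lies in a half-space.** Call a pattern $(d_P)$ *bad* if no nonzero linear form is nonnegative on all the $d_P$. In that case some linear combination of the $d_P$ with positive integer coefficients is zero.

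Fix a closed walk $P_1,\dots,P_N$ in $\mathcal G$ that visits every pair, with indices modulo $N$. Put $y_j=c_{P_jP_{j+1}}$. Then $y_j-y_{j-1}$ is parallel to $L_{P_j}$.

For a bad pattern, scale the vanishing combination and distribute its coefficients over the visits of the walk. This gives positive integers $n_j$ with
$$\sum_{j=1}^N n_jd_{P_j}=0,\qquad n_j\|d_{P_j}\|>\|y_j-y_{j-1}\|.$$
Put $w_j=\sum_{i\le j}n_id_{P_i}$. Let $X$ consist of $0$ and the points $w_j$ of all bad patterns. This finite set does not depend on $\rho$ or $m$.

Choose $\rho$ so large that (F4) gives a monochromatic set $z_0+rX\subset U'$. Suppose its pattern is bad, and let $w_j$ be the points chosen for that pattern.

Let $p^{(j)}$ be the common good tile of the lines $L_{P_j}+z_0+rw_j$ and $L_{P_{j+1}}+z_0+rw_j$. It is located at $z_0+rw_j+y_j\in U$. The tiles $p^{(j-1)}$ and $p^{(j)}$ both lie on the line $L_{P_j}+z_0+rw_j$. Their locations differ by
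$$rn_jd_{P_j}+(y_j-y_{j-1}),$$
which is a positive multiple of $d_{P_j}$. So $\tau(p^{(j-1)})<\tau(p^{(j)})$ for every $j$ modulo $N$, which is impossible.

Hence there is a nonzero linear form $f$ with $f(d_P(z_0))\ge0$ for all $P\in\mathcal G$.

**Step 3: the contradiction.** By Lemma 3, $f$ has a constant strict sign on $\gamma_g\mathcal D$ for some $g$. Consider the hexagon at the joint $c_g+z_0$. By Lemma 4, its six lines have the form $L_P+z_0$ with $P\in\mathcal G$.

Each of their directions $d_P(z_0)$ is, up to sign, the corresponding vector of $\gamma_g\mathcal D$. Since $f(d_P(z_0))\ge0$, all six signs are the same. By Lemma 6, $\tau$ either increases at every step around the hexagon or decreases at every step. Both are impossible.

So for large $m$, the smooth complete fan $\Sigma$ in $\mathbb R^{22}$ is not shellable. Taking the product with the complete fan in $\mathbb R$ preserves smoothness and completeness, and it suspends the sphere. Links in shellable complexes are shellable, so the theorem follows for all $d\ge22$. ∎

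## 5. What remains open

The examples are not claimed to be minimal. The least dimension of a non-shellable complete simplicial fan lies between 4 and 22. The arguments here do not decide whether all two-dimensional Cohen–Macaulay complexes, or all order complexes of Cohen–Macaulay posets, are partitionable.
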